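# On the NP-hardness of posterior computation in the Calderón problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of Bayesian inference on the potential of a Schrödinger equation in the unit ball of $\mathbb R^3$, when the complete Dirichlet-to-Neumann map is observed at noise level $N^{-1/2}$. The prior is a rescaled Whittle–Matérn field of any integer regularity $\alpha\ge2$. We prove that, unless $\mathrm{NP}=\mathrm{RP}$, no randomised algorithm computes the posterior mean, or a posterior sample, to precision $N^{-1/4}$ in time polynomial in $N$. This holds for data generated by a small smooth potential, and even if that potential is revealed to the algorithm. The proof finds a pattern-forming instability of the posterior. Near its onset the log-posterior reduces to a magnetic Ginzburg–Landau functional, whose coefficients can be prescribed through the ground truth.

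## 1. Introduction

The Bayesian solution of an inverse problem with forward map $\mathcal G$, data $Y$ and prior $\Pi$ is the posterior measure
$$d\Pi(\theta|Y)\propto \exp\Big(N\langle Y,\mathcal G(\theta)\rangle-\tfrac N2\|\mathcal G(\theta)\|^2\Big)\,d\Pi(\theta).\tag{1.1}$$
For non-linear $\mathcal G$ this measure need not be log-concave, and it is a basic question whether it can be computed at a cost polynomial in $N$.

Nickl and Wang [NW] gave a positive answer for a Schrödinger equation whose solution is measured in the interior of the domain. They asked for a wider understanding of the complexity of such problems. Several other PDE models have since been treated by their method. One might therefore hope that a Gaussian prior, an identifiable PDE model, a smooth ground truth and a good initialiser always suffice. We show that they do not. It is enough to move the measurements of the Schrödinger equation to the boundary.

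### 1.1. Basic setting and contributions

Let $\mathcal O$ be the unit ball of $\mathbb R^3$. For a potential $f$, the Dirichlet-to-Neumann map $\Lambda_f$ sends the boundary values of a solution of $-\Delta \mathsf u+f\mathsf u=0$ to its normal derivative. Recovering $f$ from $\Lambda_f$ is the Calderón problem in Schrödinger form. The map $f\mapsto\Lambda_f$ is injective [SU]. Our result, stated precisely in Theorem 2.1, is the following.

**Theorem 1.1.** *Suppose $\Lambda_f$ is observed in Gaussian white noise of level $N^{-1/2}$, and the prior is a rescaled Whittle–Matérn field of integer regularity $\alpha\ge2$. Suppose a randomised algorithm computes the posterior mean, or a posterior sample, to $L^2$-precision $N^{-1/4}$ in polynomial time, for all smooth ground truths in the unit ball of $H^\alpha$. Then $\mathrm{NP}=\mathrm{RP}$.*

The equation, the domain, the measurements and the base prior are fixed. An instance of an NP-complete problem enters only through the ground truth and the value of $N$.

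The mechanism is as follows. A rapidly oscillating potential is almost invisible to the linearised forward map. At second order it acts like an anisotropic medium, and the resulting signal is not in the closure of the range of the linearisation. When the data contain enough of this signal, the posterior prefers an oscillating potential to the zero potential. The frequency and depth profile of the oscillation are then selected by a spectral problem, but its phase is free. We tune the data close to the threshold of this instability. The slowly varying complex amplitude of the oscillation then minimises a Ginzburg–Landau functional, and we choose the coefficients of this functional so that its minimisers are the 3-colourings of a given planar graph.

### 1.2. Discussion of related literature

**1.2.1. Polynomial time guarantees.** The method of [NW] rests on local log-concavity of the posterior, which follows from a polynomial stability estimate for the linearised forward map. It is developed further in [BN, N, Alt, CN]. Wang [W] recently supplied a polynomial time initialiser for the Darcy problem. The required stability fails for boundary data: the Calderón problem is only logarithmically stable [Al, M]. Instability does not by itself imply hardness, since any linear problem with a Gaussian prior has a Gaussian posterior.

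**1.2.2. Lower bounds.** The closest negative result is due to Bandeira, Maillard, Nickl and Wang [BMNW]. They construct regression maps for which local Markov chains, started unfavourably, need exponential time. Lower bounds against all algorithms are known when the hard instance is built into a non-Gaussian prior [GJ+] or into the measurement design [CP]. Theorem 1.1 concerns a classical forward map and a standard prior, and it covers all algorithms and all initialisations.

**1.2.3. The Bayesian Calderón problem.** MCMC has been used in impedance tomography since [KKSV]. Abraham and Nickl [AN] proved posterior consistency for rescaled Gaussian priors. They note that, by [HSV], the posterior mean can be computed at each fixed noise level. Our concern is the dependence of the cost on the noise level.

**1.2.4. Origin of the techniques.** That oscillations produce effective anisotropy is classical in homogenisation [KV, T]. Amplitude equations come from the theory of pattern formation [CH]; see [FHSS] for a variational derivation in a different setting. A hyperbolic interpretation of the linearised Calderón problem on the disk appears in [Li]. The variance bound in Proposition 3.2 is a form of the random-field argument familiar from spin glass theory.

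### 1.3. Notations and conventions

Constants $c,C>0$, and those implied by $\lesssim$ and $\simeq$, depend only on $\alpha$ and may change from line to line. An unadorned norm is an $L^2$ or $\ell^2$ norm. We write $|\theta|_*$ for the $H^{-1/2}(\mathbb R^3)$ norm of the extension of $\theta$ by zero. Points of the half-space $\mathbb R^3_+$ are $X=(x,z)$ with $z>0$, and
$$\hat q(\xi,z)=\frac1{2\pi}\int q(x,z)e^{i\xi\cdot x}dx,\qquad \mathcal L\phi(s)=\int_0^\infty\phi(z)e^{-sz}dz.$$
For a bilinear map $Q$ we abbreviate $Q(q)=Q(q,q)$.

## 2. Main results for the Calderón model

### 2.1. Measurement model, prior and posterior

Fix a smooth increasing link function $\Phi:\mathbb R\to(-2,2)$ with $\Phi(t)=t$ on $[-1,1]$. Let $S_j$ be real orthonormal spherical harmonics, ordered by their degrees $l_j$. We observe
$$Y_{jk}=\mathcal G(\theta_0)_{jk}+N^{-1/2}g_{jk},\qquad 
\mathcal G(\theta)_{jk}=\frac{\langle(\Lambda_{\Phi\circ\theta}-\Lambda_0)S_j,S_k\rangle}{\sqrt{(l_j+1/2)(l_k+1/2)}},\qquad j,k\ge1,$$
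where the $g_{jk}$ are independent standard normal variables. This is white noise in the Hilbert–Schmidt operators from $H^{1/2}(\partial\mathcal O)$ to $H^{-1/2}(\partial\mathcal O)$.

Let $\alpha\ge2$ be an integer. Let $\theta'$ be the Whittle–Matérn field conditioned to vanish outside $\mathcal O$. This is the centred Gaussian variable in $C(\bar{\mathcal O})$ with reproducing kernel Hilbert space
$$\mathcal H=\overline{C_c^\infty(\mathcal O)},\qquad \|\theta\|_{\mathcal H}^2=\langle\theta,(1-\Delta)^\alpha\theta\rangle .$$
The prior $\Pi$ is the law of $\tau\theta'$, with the scaling of [NW]:
$$\tau=N^{-3/(4\alpha+6)},\qquad\delta=N^{-1/2}/\tau=N^{-\alpha/(2\alpha+3)}.$$
The posterior is given by (1.1).

### 2.2. Lower bounds for Bayesian posterior computation

An *algorithm* is a randomised Turing machine with input $N$. In time $T$ it can read $T$ digits of the $Y_{jk}$ with $j,k\le T$. It may also evaluate the ground truth $\theta_0$ to accuracy $1/T$. Its output $\hat\theta$ is a function that is piecewise constant on a cubic grid.

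**Theorem 2.1.** *Suppose that an algorithm runs in time polynomial in $N$, and has one of the following properties for all large $N$ and all $\theta_0\in C_c^\infty(\mathcal O)$ with $\|\theta_0\|_{\mathcal H}\le1$.*

**i)** *With probability at least $1/2$, $\ \|\hat\theta-E^\Pi[\theta|Y]\|_{L^2}\le N^{-1/4}$.*

**ii)** *The output can be coupled with a draw $\theta\sim\Pi(\cdot|Y)$ so that $\|\hat\theta-\theta\|_{L^2}\le N^{-1/4}$ with probability at least $1/2$.*

*Then $\mathrm{NP}=\mathrm{RP}$. Moreover, under the randomised exponential time hypothesis, neither property can be achieved in time $\exp(N^c)$, for some $c>0$.*

Property ii) holds for any sampler with sufficiently small error in total variation or Wasserstein distance.

**Remark 2.2 (Scope).** The guarantees of [NW] are uniform over a Sobolev ball of ground truths and hold at every precision $N^{-P}$. Theorem 2.1 excludes guarantees of this form. It is a worst-case statement, and the hard $\theta_0$ depend on $N$. It concerns computation of the posterior, not estimation of $\theta_0$ at the logarithmic statistical rate. The hard potentials concentrate near $\partial\mathcal O$, so the setting of [AN], with conductivities that are known near the boundary, is not covered.

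## 3. Two general reductions

### 3.1. Concentration of the posterior near Tikhonov minimisers

**Lemma 3.1.** *The map $\mathcal G$ is bounded. If $\|\theta\|_\infty,\|\theta'\|_\infty\le1$, then $\|\mathcal G(\theta)-\mathcal G(\theta')\|\lesssim|\theta-\theta'|_*$.*

*Proof.* Let $|f|,|f'|\le2$. The bilinear form of $\Lambda_f-\Lambda_{f'}$ is $\int(f-f')\mathsf u\mathsf v$, where the solutions $\mathsf u,\mathsf v\in H^1(\mathcal O)$ depend boundedly on their traces. By extension, it suffices to bound the Hilbert–Schmidt norm of this form on $H^1(\mathbb R^3)$. Its square is $\langle f-f',K^2*(f-f')\rangle$ with $K=e^{-|X|}/(4\pi|X|)$. The Fourier transform of $K^2$ is $\lesssim(1+|\cdot|)^{-1}$. ∎

Define the Tikhonov functional
$$J(\theta)=\|\theta\|_{\mathcal H}^2+\delta^{-2}\|\mathcal G(\theta)-\mathcal G(\theta_0)\|^2 .$$

**Proposition 3.2.** *Let $c_1>0$ be small, $\epsilon=N^{-c_1}$ and $\|\theta_0\|_{\mathcal H}\le c_1$. Let $\mathcal A$ be the set of $\theta$ with $\|\theta\|_\infty\le1$ for which some $\theta'\in\mathcal H$ satisfies*
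$$|\theta-\theta'|_*\le4\delta\epsilon,\qquad J(\theta')\le\inf J+C\epsilon .$$
*The following hold for large $N$.*

**i)** *With probability at least $1-e^{-N^c}$, $\ \int_{\mathcal A^c}(1+\|\theta\|_\infty)\,d\Pi(\theta|Y)\le e^{-N^c}$.*

**ii)** *For every $e\in\ell^2$, $\ E\operatorname{Var}(\langle\mathcal G(\theta),e\rangle|Y)\lesssim\delta N^{-1/2}\|e\|^2$.*

*Proof.* The unit ball of $\mathcal H$ has $|\cdot|_*$-entropy $\lesssim t^{-6/(2\alpha+1)}$ at radius $t$. By [LL, Theorem 1.2], an entropy bound $t^{-\gamma}$ with $\gamma<2$ implies a small ball exponent $\lesssim t^{-2\gamma/(2-\gamma)}$. Hence $-\log\Pi(|\theta|_*\le t)\lesssim(t/\tau)^{-3/(\alpha-1)}$. At $t=\delta$, both bounds are smaller than $\tau^{-2}=\delta^{-3/\alpha}$ by a power of $N$. So for small $c_1$, both are at most $\epsilon^2\tau^{-2}$ at $t=\delta\epsilon$.

By Borell's inequality [GN, Theorem 2.6.12], $e^{\epsilon^2/\tau^2}$ closed balls of radius $2\delta\epsilon$ cover all but $e^{-c/\tau^2}$ of the prior mass. Also $\Pi(\|\theta\|_\infty>1/2)\le e^{-c/\tau^2}$. Let $\theta_i$ be the element of least $\mathcal H$-norm in the $i$-th ball. Separation by a half-space shows that this ball has prior mass at most $\exp(-\|\theta_i\|_{\mathcal H}^2/2\tau^2)$. We discard the balls with $\|\theta_i\|_\infty>1$, intersect the others with $\{\|\theta\|_\infty\le1\}$, and make them disjoint. The resulting cells $C_i$ still cover all but $e^{-c/\tau^2}$ of the prior mass.

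Put $D(\theta)=\mathcal G(\theta)-\mathcal G(\theta_0)$ and $D_i=D(\theta_i)$. The log-likelihood ratio is $\lambda(D(\theta))$, where $\lambda(D)=\sqrt N\langle g,D\rangle-N\|D\|^2/2$. We have
$$\lambda(D)=\lambda(D_i)+\lambda(D-D_i)-N\langle D_i,D-D_i\rangle,$$
and $\|D-D_i\|\lesssim\delta\epsilon$ on $C_i$. Since $Ee^\lambda=1$, Markov's inequality and a union bound give, with probability at least $1-Ce^{-c\epsilon^2/\tau^2}$ and for all $i$,
$$\int_{C_i}e^{\lambda(D-D_i)}d\Pi\le e^{\epsilon/\tau^2}\Pi(C_i),\qquad|\langle g,D_i\rangle|\le3\epsilon\tau^{-1}\|D_i\|.$$
As $N\delta^2=\tau^{-2}$, it follows that
$$\int_{C_i}e^{\lambda(D)}d\Pi\le\exp\Big(-\frac{J(\theta_i)-C\epsilon(1+J(\theta_i))}{2\tau^2}\Big).$$
By Markov's inequality again, the integral of $(1+\|\theta\|_\infty)e^{\lambda(D)}$ outside the cells is at most $e^{-c/\tau^2}$, with probability at least $1-e^{-c/\tau^2}$.

Now choose $\theta^*$ with $J(\theta^*)\le\min(\inf J+\epsilon,c_1^2)$. By the Cameron–Martin formula, the set $\theta^*+\{|\theta|_*\le\delta\epsilon,\ \|\theta\|_\infty\le1/2\}$ has prior mass at least $\frac12\exp(-\|\theta^*\|_{\mathcal H}^2/2\tau^2-\epsilon^2/\tau^2)$. Jensen's inequality on this set and a Gaussian tail bound give
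$$\int e^{\lambda(D)}d\Pi\ge\exp\Big(-\frac{\inf J+C\epsilon}{2\tau^2}\Big)$$
with probability at least $1-e^{-c\epsilon^2/\tau^2}$. Division proves i).

For ii), let $e$ be a unit vector and $g_e=\langle g,e\rangle$. The derivative of $E^\Pi[\langle D,e\rangle|Y]$ with respect to $g_e$ is $\sqrt N\operatorname{Var}(\langle D,e\rangle|Y)$. Gaussian integration by parts gives
$$\sqrt N\,E\operatorname{Var}(\langle D,e\rangle|Y)=E\big[g_e\,E^\Pi[\langle D,e\rangle|Y]\big]\lesssim\delta .$$
The last step uses i), the bound $\|D\|\lesssim\delta$ on $\mathcal A$, and the boundedness of $\mathcal G$. ∎

### 3.2. Ginzburg–Landau functionals that encode colourings

Deciding whether a connected planar graph $\mathbb G$ is 3-colourable is NP-complete [GJS]. Let $\mathbb G$ have $n$ vertices. Call $v\in\mathbb C^n$ an *approximate colouring* if $|v_i|=1+O(n^{-3})$ for all $i$, and $v_j/v_i=e^{\pm2\pi i/3}+O(n^{-3})$ along every edge. For large $n$, rounding each $v_i/v_1$ to a cube root of unity then gives a proper colouring.

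For real functions $a,w$ on $\mathbb R^2$ and complex $\psi\in H^1(\mathbb R^2)$, put
$$\mathcal E_2(\psi)=\int|\partial_1\psi|^2+|(i\partial_2-a)\psi|^2+w|\psi|^2\,dy,\qquad\mathcal E(\psi)=\mathcal E_2(\psi)+\int|\psi|^4dy .$$

**Proposition 3.3.** *From $\mathbb G$ one can construct in polynomial time smooth functions $a$, $w-1$ and $\chi_1,\dots,\chi_n$. They are supported in a square of side $O(n)$, and their derivatives of order $j$ are at most $C_jn^{C(j+1)}$. If $\mathbb G$ is 3-colourable, there is $\psi^*$ supported in this square, with $\|\psi^*\|_{H^1}\le n^C$, such that*
$$\mathcal E(\psi)\le\mathcal E(\psi^*)+n^{-30}\quad\Longrightarrow\quad\psi_i:=\int\psi\chi_i\ \text{ is an approximate colouring.}$$

*Proof.* For each edge, add a new vertex adjacent to both of its ends. The new graph is planar, and its $n'=O(n)$ edges are partitioned into triangles.

Every planar graph has a visibility representation on an $O(n)\times O(n)$ grid, computable in polynomial time [TT]. In it, vertices are disjoint horizontal segments, and edges are non-overlapping vertical segments that meet only the segments of their two ends. Scale by ten and thicken. This gives vertex rectangles $R_i$ of height one, joined by edge rectangles $S_e$ of width one and length $l_e\in[9,Cn]$.

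Let $t=n^{-10}$, and take neighbourhoods in the maximum norm. Consider the function equal to $1$ on the $t$-neighbourhoods of the $R_i$, to $t\sqrt{l_e}$ on the rest of the $t$-neighbourhood of $S_e$, and to $t^2$ elsewhere. Let $f$ be its mollification at scale $t$. Let $a$ be a sum of unit-scale bumps, one at the middle of each $S_e$. We take $a$ independent of $y_1$ near $S_e$, with $\int a\,dy_2=\pi$ along $S_e$. Let $\chi_i$ be a unit-scale bump of integral one in $R_i$.

Let $\mathcal S$ be a square of side $O(n)$ that contains all these sets with a margin. Choose $\omega\ge0$ equal to $0$ on $\mathcal S$ and to $1+2t^4$ outside $2\mathcal S$. Set $w=\Delta f/f-2f^2+\omega$. Writing $\psi=fv$ and integrating by parts gives
$$\mathcal E(\psi)+\int_{2\mathcal S}f^4\ \ge\ \int f^2\big(|\partial_1v|^2+|(i\partial_2-a)v|^2\big)+\int_{2\mathcal S}f^4(|v|^2-1)^2,\tag{3.1}$$
with equality if $v$ is supported in $\mathcal S$.

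Given a colouring of the enlarged graph by cube roots of unity $v_i$, let $v=v_i$ on the $2t$-neighbourhood of $R_i$. On the rest of the $2t$-neighbourhood of an edge $e=ij$, let $v$ be $e^{-i\int a\,dy_2}$ times the linear interpolation from $v_i$ to $-v_j$. Extend $v$ to a bounded $C$-Lipschitz function supported in $\mathcal S$, and put $\psi^*=fv$. Since $|v_i+v_j|=1$, the right side of (3.1) is at most $n't^2+Cn^4t^3$.

Now suppose $\mathcal E(\psi)\le\mathcal E(\psi^*)+t^3$. On $R_i$ we have $f=1$ and $a=0$. By (3.1) and the Poincaré and trace inequalities, $|\psi_i|=1+O(n^2t)$, and $v=\psi_i+O(n^2t)$ in $L^2$ on each adjacent end of an edge rectangle. By Cauchy–Schwarz on vertical lines, $S_e$ contributes at least $t^2(|\psi_i+\psi_j|^2-Cn^2t)$ to (3.1). The sum of $|\psi_i+\psi_j|^2$ over the edges of a triangle $ijk$ is
$$|\psi_i|^2+|\psi_j|^2+|\psi_k|^2+|\psi_i+\psi_j+\psi_k|^2 .$$
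Hence $|\psi_i+\psi_j+\psi_k|^2\le Cn^4t=Cn^{-6}$ for every triangle, and the claim follows. ∎

## 4. Proofs for the Calderón model

Fix a small $c_0>0$ and set
$$\rho=N^{-c_0},\qquad\kappa=(\rho\delta)^{-1/2},\qquad h=(\delta/\rho)^{1/(2\alpha+1)},\qquad L=\tfrac2\pi\log\kappa .$$
For $c_0$ small enough, each of $\rho$, $h$, $\kappa^{-1}$, $\kappa N^{-1/4}$, $\epsilon/\rho^2$ and $\tau/\rho^2$ is a negative power of $N$.

Given a graph with $n$ vertices, put
$$\ell=n^{C_1},\qquad N=\ell^{C_2},$$
where $C_1,C_2$ are large integers depending only on $\alpha$. The constants $c,C$ do not depend on $C_1,C_2$. We take $n$ large. Since $L=O(\log n)$, we then have $L^C\le n$ and $e^{C\sqrt L}\le n$.

We write $x\prec y$ for $|x|\le n^Cy$. A quantity is *negligible* if it is at most $\ell^CN^{-c}$. By the choice of $C_2$, it is then below $\ell^{-100}$.

The key result is the following.

**Proposition 4.1.** *There is $\mathbf c\in[1/n,n]^4$, depending only on $n$ and $\alpha$, with the following property. From $\mathbb G$ and any approximation of $\mathbf c$ within $1/N$, one can construct $\theta_0\in C_c^\infty(\mathcal O)$ and, up to a common factor, linear functionals $\mathfrak l_1,\dots,\mathfrak l_n$, such that*
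$$\|\theta_0\|_{\mathcal H}\le\rho\ell^C,\qquad|\mathfrak l_i(\theta)|\le\kappa\ell^C|\theta|_* .$$
*These are given by smooth functions with polynomially bounded derivatives, which can be evaluated to accuracy $1/T$ in time polynomial in $N,T$.*

*Suppose $\mathbb G$ is 3-colourable. Then there are complex vectors $e_i$ with $\|e_i\|\prec1$ such that, whenever $J(\theta)\le\inf J+\rho^2\ell^{-3}$, the vector $(\mathfrak l_i(\theta))$ is an approximate colouring and*
$$|\mathfrak l_i(\theta)-\kappa^2\langle\mathcal G(\theta),e_i\rangle|\lesssim n^{-3}.\tag{4.1}$$

**Proof of Theorem 2.1.** Let $\mathbb G$ be 3-colourable and take $\theta_0$ from Proposition 4.1. For $\theta\in\mathcal A$, the proposition applies to the associated $\theta'$, since $\epsilon/\rho^2$ is negligible. Passing from $\theta'$ to $\theta$ changes $\mathfrak l_i$ by at most $C\kappa\ell^C\delta\epsilon$, and $\kappa^2\mathcal G$ by at most $C\epsilon/\rho$. Both are negligible. So the conclusions of Proposition 4.1 hold on all of $\mathcal A$. By Proposition 3.2 i), a posterior draw gives an approximate colouring with probability $1-o(1)$.

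We turn to the mean. By Proposition 3.2 ii), the expected posterior variance of $\kappa^2\langle\mathcal G,e_i\rangle$ is $\prec\kappa^4\delta N^{-1/2}=\tau/\rho^2$, which is negligible. By Chebyshev's inequality, with probability $1-o(1)$ there is a single $\theta\in\mathcal A$ at which all these $n$ variables are within $n^{-3}$ of their posterior means. Integrating (4.1) over $\mathcal A$, and using Proposition 3.2 i) on $\mathcal A^c$, gives
$$\mathfrak l_i\big(E^\Pi[\,\cdot\,|Y]\big)=\mathfrak l_i(\theta)+O(n^{-3}).$$
So the posterior mean also gives an approximate colouring.

An $L^2$ error of size $N^{-1/4}$ changes the $\mathfrak l_i$ negligibly. Under either hypothesis, the output $\hat\theta$ therefore yields a proper colouring with probability at least $1/2-o(1)$.

The algorithm can be simulated with polynomial overhead. If it runs for time $T\ge N$, compute $\mathcal G(\theta_0)_{jk}$ for $j,k\le T$ to accuracy $T^{-3}$, and add Gaussian noise. This means solving polynomially many Dirichlet problems in the ball, with polynomially bounded smooth data, to polynomial accuracy. The law of the simulated data is correct up to $o(1)$ in total variation.

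Finally, try all approximations of $\mathbf c$ on a grid of mesh $1/N$. Stop each run at the time bound, and accept if some run yields a proper colouring of $\mathbb G$. This decides planar 3-colourability with one-sided error in time polynomial in $n$ and $T$. Both assertions follow. ∎

The rest of the paper proves Proposition 4.1.

### 4.1. Analytical properties of the forward map

Let $\mathcal M:\mathbb R^3_+\to\mathcal O$ be a Möbius map with conformal factor $\Omega=h\varpi$, where $\varpi(X)=|(0,0,1)+hX/2|^{-2}\le1$. We use the Kelvin identity (see [GGS])
$$\Delta^j(\Omega^{3/2-j}f\circ\mathcal M)=\Omega^{3/2+j}(\Delta^jf)\circ\mathcal M .$$
Let $\mathbf H$ be the completion of $C_c^\infty(\mathbb R^3_+)$ for $H(q)=\langle q,(-\Delta)^\alpha q\rangle$. Put
$$\|q\|_{\mathcal X}=\|z^{-\alpha}q\|,\qquad|q|_1=\|z^{1/2}q\| .$$
By Hardy's inequality, $\|q\|_{\mathcal X}^2\lesssim H(q)$. To $\theta\in\mathcal H$ we associate
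$$U=\rho^{-1}\Omega^{3/2-\alpha}\,\theta\circ\mathcal M,\qquad q=\kappa\,\Omega^2\,\theta\circ\mathcal M=\varpi^{\alpha+1/2}U .$$
The map $\theta\mapsto U$ is an isomorphism onto $\mathbf H$, and $H(U)=\rho^{-2}\langle\theta,(-\Delta)^\alpha\theta\rangle\le\rho^{-2}\|\theta\|_{\mathcal H}^2$.

The Kelvin transform with $j=1$ turns the potential $\theta$ into $q/\kappa$. It turns the form $\int_{\mathcal O}|\nabla\mathsf u|^2+\frac12\int_{\partial\mathcal O}\mathsf u^2$ into the Dirichlet integral on $\mathbb R^3_+$. On the harmonic extension of $S_j$, this form equals $l_j+1/2$. We may thus represent data by their values on pairs of harmonic functions $\mathsf e_\eta=e^{i\eta\cdot x-|\eta|z}$, with norm
$$\|y\|^2=(2\pi)^{-4}\iint|y(\eta,\eta')|^2\frac{d\eta\,d\eta'}{|\eta||\eta'|}.$$

Let $G$ be the Dirichlet Green operator of $-\Delta$ on $\mathbb R^3_+$. For $\|\theta\|_\infty$ small,
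$$\Gamma(\theta):=\kappa^2\mathcal G(\theta)=\kappa Aq-Q(q)+R,\qquad Aq=\int q\,\mathsf e_\eta\mathsf e_{\eta'},\qquad Q(q,q')=\int q\,\mathsf e_\eta\,G(q'\mathsf e_{\eta'}).\tag{4.2}$$
Here $R$ has the form of $Q(q)$, with $G$ replaced by $G-(-\Delta+q/\kappa)^{-1}$. Hardy's inequality bounds $z^{-1}Gz^{-1}$ on $L^2$. Hence
$$|Q(q,q')(\eta,\eta')|\lesssim\|zq\,e^{-c|\eta|z}\|\,\|zq'e^{-c|\eta'|z}\|.\tag{4.3}$$
Since $|z^2q/\kappa|\lesssim\|\theta\|_\infty$, the remainder $R$ obeys (4.3) with the extra factor $\|\theta\|_\infty\lesssim\rho H(U)^{1/2}$.

Any kernel obeying (4.3) has norm $\lesssim|q|_1|q'|_1$. On $\{|\eta|,|\eta'|\ge\sigma\}$, with $\sigma\le1$, both its norm and its supremum are $\lesssim\sigma^{-2\alpha-2}\|q\|_{\mathcal X}\|q'\|_{\mathcal X}$.

The kernel of $A^*A$ is $c|X-\bar X'|^{-2}$, where $\bar X'$ is the reflection of $X'$. The Hardy–Littlewood–Sobolev inequality gives
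$$\|Aq\|\lesssim\|q\|_{L^{3/2}}\lesssim\|(1+|X|)^{3/4}q\|.\tag{4.4}$$

Put $m=\eta+\eta'$ and $\zeta=(\eta-\eta')/2$. Introduce elliptic coordinates $u>0$, $v\in[0,2\pi)$ by
$$s:=|\eta|+|\eta'|=|m|\cosh u,\qquad|\eta|-|\eta'|=|m|\cos v .$$
Then $d\eta\,d\eta'/(|\eta||\eta'|)=dm\,du\,dv$. Let $E$ denote averaging over $v$, and let $P=I-E$. These are orthogonal projections. Since $Aq=2\pi\mathcal L\hat q(m,\cdot)(s)$, we have $PA=0$. Moreover
$$B(q):=H(q)+\kappa^2\|Aq\|^2=\int B_{|\xi|}(\hat q(\xi,\cdot))\,d\xi,$$
where
$$B_k(\phi)=H_k(\phi)+\frac{\kappa^2}{2\pi}\int_0^\infty|\mathcal L\phi(k\cosh u)|^2du,\qquad H_k(\phi)=\langle\phi,(k^2-\partial_z^2)^\alpha\phi\rangle .$$
Finally, let $G_k$ have kernel $\frac12\int_{|z-z'|}^{z+z'}e^{-kt}dt$. For real $q$,
$$Q(q)(\eta,\eta')=\int\big\langle G_{|\eta-\xi|}e^{-|\eta|z}\hat q(\xi),\,e^{-|\eta'|z}\hat q(\xi-m)\big\rangle\,d\xi .\tag{4.5}$$

The next lemma, proved in Appendix B, shows that the part $EQ$ of the quadratic signal can be cancelled by a negligible change $T/\kappa$ of the potential.

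**Lemma 4.2.** *Suppose that $B(q)$, $\|(z+z^{-1})q\|$ and $\|(z+z^{-1})q'\|$ are at most $\ell^C$. Then there is $T\in\mathbf H$ with*
$$\|AT-EQ(q,q')\|\le\ell^{-20},\qquad H(T)\le\ell^{C'}.$$
*If the weighted bounds also hold for $|X|q$ and $|X|q'$, then $\|(1+|X|)T\|\le\ell^{C'}$.*

### 4.2. The instability and the choice of ground truth

Put $b=4\alpha+4$ and $\beta=2\alpha+4$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. To a field $\mathbf M(x)=\begin{pmatrix}M_1&M_2\\M_2&-M_1\end{pmatrix}$ we associate the data vector
$$r_{\mathbf M}=c_*\,\chi(4|m|/s)\ \hat{\mathbf M}(m):\big(\zeta\otimes\zeta-\tfrac18m\otimes m\big)\,s^be^{-s}.$$
The constant $c_*\simeq L^\beta$ is fixed in Lemma 4.3. The $v$-average of $\zeta\otimes\zeta$ is $m\otimes m/8$ plus a multiple of the identity. Hence $Pr_{\mathbf M}=r_{\mathbf M}$. Also $\|r_{\mathbf M}\|\prec\|\mathbf M\|$.

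By (4.5), there are forms $W_1(\xi,\xi')$ and $W_2(\xi,\xi')$ such that
$$W_{\mathbf M}(q):=2\langle r_{\mathbf M},Q(q)\rangle=\sum_{j=1,2}\frac1{2\pi}\iint\overline{\hat M_j(\xi-\xi')}\;W_j(\xi,\xi')[\hat q(\xi),\hat q(\xi')]\,d\xi\,d\xi'.$$
Each is an integral over $\zeta$ of $e^{-|\eta'|z}G_{|\zeta-(\xi+\xi')/2|}e^{-|\eta|z}$, against a weight of size $c_*s^be^{-s}$. On the support of the weight, $|\eta|\simeq|\eta'|\simeq|\zeta|\simeq s$.

After the substitution $\zeta\to\zeta+(\xi+\xi')/2$, each derivative in $(\xi,\xi')$ costs at most a factor $1+s^{-1}$. By (4.3), and since $b>2\alpha+2$, we conclude:

(W) *As forms on $L^2(z^{-2\alpha}dz)$, the $W_j$ and their first two derivatives in $(\xi,\xi')$ are bounded by $Cc_*$.*

If $\xi$ has polar coordinates $(k,\vartheta)$, rotation invariance gives
$$W_1(\xi,\xi)=\cos(2\vartheta)W_0(k),\qquad W_2(\xi,\xi)=\sin(2\vartheta)W_0(k),$$
where
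$$W_0(k)[\phi]=c\,c_*\int_0^\infty t^{b+1}e^{-2t}\int_0^{2\pi}\cos(2\vartheta)\,\big\langle G_{|te^{i\vartheta}-k|}e^{-tz}\phi,\,e^{-tz}\phi\big\rangle\,d\vartheta\,dt .\tag{4.6}$$
We have $W_0(0)=0$. Also $W_0(k)\ge0$, by the spectral theorem and the angular integral (A.1) below. Put $\nu(k)=\sup_\phi W_0(k)[\phi]/B_k(\phi)$.

**Lemma 4.3.** *For large $L$ there are $c_*\simeq L^\beta$ and $k_*=(1+o(1))L$ with the following properties.*

**i)** *$\nu(k_*)=1$, and $\nu(k)\le1-c\min(1,\log^2(k/k_*))$ for all $k$.*

**ii)** *For $|\log(k/k_*)|\le c$, the eigenvalue $\nu(k)$ is simple, with spectral gap at least $cL^{-2/3}$. Let $\phi_k$ be its real eigenfunction, with $B_k(\phi_k)=1$. Then $\nu(k)$ and $\phi_k(\cdot/k)\in H_0^\alpha(0,\infty)$ are smooth in $k$, and each derivative is bounded by a power of $L$.*

**iii)** *For these $k$, $\ \|(1+z)^3\phi_k\|\le L^C$.*

**iv)** *For $\phi_*=\phi_{k_*}$, $\ \gamma:=B_{k_*}(\phi_*)-H_{k_*}(\phi_*)\ge e^{-C\sqrt L}$.*

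The proof is in Appendix A. Put $\xi_*=(k_*,0)$, $d_1=-\nu''(k_*)/2$ and $d_2=2/k_*^2$. The slow variables are $y_j=x_j/(\ell\sqrt{d_j})$. With $a,w$ from Proposition 3.3 and $\varsigma(x)=\chi(|x|/\ell^6)$, define
$$M_1=(1-\ell^{-2})\varsigma^2-\ell^{-2}(w+a^2-1)(y),\qquad M_2=\sqrt2\,\ell^{-1}a(y),\qquad r=r_{\mathbf M}.\tag{4.7}$$
Then $\|r\|\prec\ell^6$. The next lemma is proved in Appendix B.

**Lemma 4.4.** *There is an explicit $\theta_0\in C_c^\infty(\mathcal O)$ with $\|\theta_0\|_{\mathcal H}\le\rho\ell^C$ and $\|\Gamma(\theta_0)+r\|\le\ell^{-12}$.*

The first three entries of $\mathbf c$ are $c_*,k_*,d_1$. Replacing them by approximations changes $r$ negligibly. So the $\theta_0$ built from the approximations satisfies $\|\Gamma(\theta_0)+r\|\le\ell^{-11}$.

Define
$$\mathcal F(\theta)=\rho^{-2}\|\theta\|_{\mathcal H}^2+\|\Gamma(\theta)+r\|^2-\|r\|^2 .$$
Call $\theta$ *admissible* if $\rho^{-1}\|\theta\|_{\mathcal H}+\|\Gamma(\theta)\|\le\ell^7$. Comparison with $\theta=0$ shows that the near-minimisers in Proposition 4.1 are admissible. For admissible $\theta$,
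$$\rho^{-2}J(\theta)=\|\Gamma(\theta_0)\|^2+\mathcal F(\theta)+O(\ell^{-4}).\tag{4.8}$$

### 4.3. The amplitude equation

Let $B^\flat$ be the form obtained from $B$ by replacing $B_k$ with $cH_k$ for $k<2/n$. The small constant $c$ is the one in (4.15) below. Put $W_+(\xi)=\max(\cos2\vartheta,0)\,W_0(k)$ and
$$\mathcal N(q)^2=B^\flat(q)-(1-\ell^{-2})\int W_+(\xi)[\hat q(\xi)]\,d\xi .$$
Let $\mathsf d(\xi)=\min(1,|\xi-\xi_*|,|\xi+\xi_*|)$. By Lemma 4.3 i), and by (W) for $k<2/n$,
$$\int(\ell^{-2}+\mathsf d(\xi)^2)\,B^\flat_{|\xi|}(\hat q(\xi))\,d\xi\prec\mathcal N(q)^2.\tag{4.9}$$

For real $q$ write $q=q_c+q_\perp$. Here $q_c$ is the $B$-orthogonal projection onto the modes $\phi_{|\xi|}$ with $\mathsf d(\xi)\le\ell^{-1/2}$. Its *envelope* $\Psi$ is defined by
$$\hat q_c(\xi_*+p)=2^{-1/2}\,\hat\Psi(p)\,\phi_{|\xi_*+p|}\quad\text{for }|p|\le\ell^{-1/2},$$
and $\hat\Psi=0$ elsewhere. The splitting is orthogonal for $\mathcal N$. By (4.9) and the spectral gap,
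$$B^\flat(q_\perp)\prec\ell\,\mathcal N(q_\perp)^2.\tag{4.10}$$

**Lemma 4.5.** *There is $g\in[1/n,n]$ such that the following hold, with $\Theta=\sqrt{d_1d_2}/g$ and $\Psi(x)=g^{-1/2}\ell^{-1}\psi(y)$.*

**i)** *$\mathcal N(q_c)^2=(1+o(1))\,\Theta\ell^{-2}\|\psi\|_{H^1}^2$, and*
$$B^\flat(q)-W_{\mathbf M}(q)\ge\Theta\ell^{-2}\mathcal E_2(\psi)+\mathcal N(q_\perp)^2-n^C\ell^{-1/2}\mathcal N(q)^2 .$$
*This holds for any $a,w$ with the support and derivative bounds of Proposition 3.3.*

**ii)** *If $\mathcal N(q)\prec\ell^{-1}$, then on $\mathcal K=\{s-|m|\ge\ell^{-40}\}$,*
$$\|PQ(q)\|_{\mathcal K}^2\ge\Theta\ell^{-2}\big(\|\psi\|_{L^4}^4-n^C\ell^{-c}\big).$$

**iii)** *There is $q=q_c$, with $\mathcal N(q)\prec\ell^{-1}$ and each derivative of $\hat\Psi\in C_c^\infty$ bounded by a power of $\ell$, such that*
$$B(q)-W_{\mathbf M}(q)+\|PQ(q)\|^2\le\Theta\ell^{-2}\big(\mathcal E(\psi^*)+n^C\ell^{-c}\big).$$

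*Proof.* **1. The cutoff $\varsigma$.** By (W), the form associated with $(M_1,M_2)=(\varsigma^2,0)$ equals
$$\int W_1(\xi,\xi)[\widehat{\varsigma q}(\xi)]\,d\xi+O(n^C\ell^{-6})\|q\|_{\mathcal X}^2.\tag{4.11}$$
We have $W_1(\xi,\xi)\le W_+(\xi)$. The non-negative operator $W_+(\xi)$ is Lipschitz in $\xi$, so its square root is $\frac12$-Hölder. The commutator of the Fourier multiplier $W_+^{1/2}$ with $\varsigma$ is therefore $\prec\ell^{-3}$. As $|\varsigma|\le1$, the expression (4.11) is at most
$$\int W_+(\xi)[\hat q(\xi)]\,d\xi+n^C\ell^{-3}\|q\|_{\mathcal X}^2 .$$
Let $W^\sharp$ be the form associated with the remaining terms of (4.7). By (4.9),
$$B^\flat(q)-W_{\mathbf M}(q)\ge(1-n^C\ell^{-1})\,\mathcal N(q)^2-W^\sharp(q).$$

**2. The quadratic terms.** The form $W_2$ vanishes at $\pm(\xi_*,\xi_*)$. By (W), it follows that $\|W_2(\xi,\xi')\|\prec\mathsf d(\xi)+|\xi-\xi'|$. Also $\int|m|^j|\hat M_2|\prec\ell^{-1-j}$ for fixed $j$, and the remaining part of $M_1$ gains a further factor $\ell^{-1}$. Young's inequality and (4.9) give
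$$W^\sharp(q,q')\prec\ell^{-1}\mathcal N(q)\,B^\flat(q')^{1/2}.$$
By (4.10), all terms of $W^\sharp(q)$ that involve $q_\perp$ are $\prec\ell^{-1/2}\mathcal N(q)^2$.

For $\xi=\xi_*+p$ and $\xi'=\xi_*+p'$, Taylor expansion gives
$$\begin{aligned}
1-\cos(2\vartheta)\nu(k)&=d_1p_1^2+d_2p_2^2+O(n^C|p|^3),\\
W_1(\xi,\xi')[\phi_k,\phi_{k'}]&=1+O(n^C(|p|+|p'|)),\\
W_2(\xi,\xi')[\phi_k,\phi_{k'}]&=(p_2+p_2')/k_*+O(n^C(|p|^2+|p'|^2)).
\end{aligned}$$
For the last line, note that $k\mapsto\phi_k$ is Lipschitz in $L^2(z^{-2\alpha}dz)$ by Hardy's inequality. We may thus replace both profiles by $\phi_*$. The resulting function is symmetric in $(\xi,\xi')$, so its linear part is determined on the diagonal.

The coupling between the frequencies near $\xi_*$ and those near $-\xi_*$ is $\prec\ell^{-10}B^\flat(q)$, by the smoothness of $a,w$. Up to an error $\prec\ell^{-1/2}\mathcal N(q)^2$, we obtain
$$\mathcal N(q_c)^2-W^\sharp(q_c)=\int d_1|\partial_1\Psi|^2+d_2|\partial_2\Psi|^2+\frac{w+a^2}{\ell^2}|\Psi|^2-\frac{2M_2}{k_*}\operatorname{Re}(\bar\Psi\,i\partial_2\Psi)\,dx .$$
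The right side equals $\Theta\ell^{-2}\mathcal E_2(\psi)$. This proves i), for any $g$.

**3. The quartic term.** Let $\mu=\ell^{c'}$ with $c'$ small, and let $\sigma=\mu^{-8}$. Let $\mathcal K'\subset\mathcal K$ be the set where
$$s-|m|\ge\sigma,\qquad s\le1/\sigma,\qquad\operatorname{dist}(m,\{0,\pm2\xi_*\})\le\mu/\ell .$$
It is invariant in $v$, and its measure is $\lesssim\sigma^{-1}\ell^{-2}$.

Suppose $\mathcal N(q)\prec\ell^{-1}$, and put $q^0=\sqrt2\operatorname{Re}(\Psi e^{-i\xi_*\cdot x})\,\phi_*$. Then $\|q\|_{\mathcal X}\prec1$, and $\|q-q^0\|_{\mathcal X}\prec\ell^{-1/2}$ by (4.10). By (4.3), $Q(q)-Q(q^0)\prec\sigma^{-C}\ell^{-1/2}$ pointwise on $\mathcal K'$.

In formula (4.5) for $q^0$, the profile enters through
$$\mathcal Q(\eta,\eta',\xi)=\langle G_{|\eta-\xi|}e^{-|\eta|z}\phi_*,\,e^{-|\eta'|z}\phi_*\rangle .$$
By (4.3) and Lemma 4.3 iii), $\mathcal Q\prec(1+s)^{-\alpha-1}$. Since $|\partial_kG_k(z,z')|\le zz'$, the function $\mathcal Q$ is also Lipschitz with constant $\prec1$. We may thus freeze $\xi$ at $\pm\xi_*$, and $m$ at $0$ or $\pm2\xi_*$. On $\mathcal K'$, with pointwise error $\prec\sigma^{-C}\ell^{-1/2}$, this gives
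$$Q(q)=\widehat{|\Psi|^2}(m)\,\mathcal Q_0(\zeta)\ \text{ near }m=0,\qquad Q(q)=\widehat{\Psi^2}(m-2\xi_*)\,\mathcal Q_2(u,v)\ \text{ near }m=2\xi_* .$$
Here $\mathcal Q_0(\zeta)=\pi\sum_\pm\mathcal Q(\zeta,-\zeta,\pm\xi_*)$, and $\mathcal Q_2=\pi\mathcal Q(\eta,\eta',\xi_*)$ evaluated at $m=2\xi_*$. Near $m=-2\xi_*$ one has the complex conjugate.

Near $m=0$, up to errors of the same order, $E$ is the angular average in $\zeta$ and $du\,dv=d\zeta/|\zeta|^2$. Define
$$g=(2\pi)^{-4}\Big(\int|P\mathcal Q_0|^2\frac{d\zeta}{|\zeta|^2}+2\iint|P\mathcal Q_2|^2du\,dv\Big).$$
Since $|P\mathcal Q_0|\le L^C|\zeta|$, we have $g\le L^C$. Cauchy–Schwarz in (4.6), with $W_0(k_*)[\phi_*]=1$, gives $g\ge L^{-C}$.

The restrictions on $s$ in $\mathcal K'$ change $g$ by $\prec\sigma^{1/2}$. Since $\|\psi\|_{H^1}\prec1$, both $|\psi|^2$ and $\psi^2$ have $H^{1/2}$ norm $\prec1$. So the restriction on $m$ costs $\prec\mu^{-1}\ell^{-2}$. For $c'$ small, Plancherel's theorem now yields
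$$\|PQ(q)\|_{\mathcal K'}^2=g\|\Psi\|_{L^4}^4+O(n^C\ell^{-2-c})=\Theta\ell^{-2}\big(\|\psi\|_{L^4}^4+O(n^C\ell^{-c})\big).\tag{4.12}$$
This proves ii).

**4. The trial state.** Obtain $\psi$ from $\psi^*$ by a smooth Fourier cutoff, so that $\hat\Psi$ is supported in $|p|\le\mu/(2\ell)$. The cutoff does not increase $\|\nabla\psi\|$, and it changes the other terms of $\mathcal E$ by $\prec\mu^{-1/2}$. Let $q=q_c$ have envelope $\Psi$.

We have $\||x|q\|_{\mathcal X}\prec\ell$, so $\|(1-\varsigma)q\|_{\mathcal X}\prec\ell^{-5}$. By (4.11), the inequality in i) is then an equality, up to its error term. Next, $Q(q)$ vanishes unless $m$ lies within $\mu/\ell$ of $\{0,\pm2\xi_*\}$. The bounds on $\mathcal Q$ hold equally for the profiles $\phi_k$, so $PQ(q)\prec\min(s,s^{-\alpha-1})$. The complement of $\mathcal K'$ thus contributes $\prec\mu^2\ell^{-2}\sigma^{1/2}=\mu^{-2}\ell^{-2}$ to $\|PQ(q)\|^2$. Together with (4.12), this proves iii). ∎

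### 4.4. Lower bound for the Tikhonov functional

**Lemma 4.6.** *For every admissible $\theta$ there is $q'\in\mathbf H$, with $B^\flat(q')\lesssim\ell^{14}$, such that*
$$\mathcal F(\theta)\ge B^\flat(q')-W_{\mathbf M}(q')+\|PQ(q')\|_{\mathcal K}^2-\ell^{-4},\tag{4.13}$$
$$\|E\Gamma(\theta)-\kappa Aq'\|_{\mathcal K\cap\{|m|\ge2/n\}}\lesssim\ell^{-20}.\tag{4.14}$$
*Moreover $q-q'$ is negligible in $\|\cdot\|_{\mathcal X}$ on $\{z\le\ell\}$.*

*Proof.* **1. Truncation in depth.** Let $Z=\ell^{41}$ and $q_1=\chi(z/Z)q=fU$. Here $|f|\le1$, $|\nabla^jf|\lesssim Z^{-j}$, and $f=0$ for $z\ge2Z$.

Take smooth tangential Fourier multipliers with $\Pi_0^2+\Pi_1^2=1$, where $\Pi_1=0$ for $|\xi|\le1/n$ and $\Pi_1=1$ for $|\xi|\ge2/n$. The commutators $[\Pi_i,\nabla^jf]$ have norm $\lesssim nZ^{-j-1}$. By Hardy's inequality, $\Pi_iq_1-f\Pi_iU$ has $\mathbf H$-norm $\lesssim(n/Z)H(U)^{1/2}$. Leibniz' rule gives
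$$H(f\Pi_0U)\lesssim H(\Pi_0U),\qquad H(f\Pi_1U)\le(1+Cn/Z)H(\Pi_1U).$$
Hence, for a small $c>0$,
$$\int_{|\xi|\ge2/n}H_{|\xi|}(\hat q_1)\,d\xi+c\int_{|\xi|<2/n}H_{|\xi|}(\hat q_1)\,d\xi\le H(U)+\ell^{-20}.\tag{4.15}$$
On $\mathcal K$ we have $|\eta|,|\eta'|\ge\ell^{-40}/2$. The contribution of $z\ge Z$ to (4.2) is therefore damped by $e^{-c\ell}$, and $R$ is negligible there. Thus
$$\Gamma(\theta)=\kappa Aq_1-Q(q_1)\quad\text{on }\mathcal K,\text{ up to a negligible error.}\tag{4.16}$$

**2. The linear signal outside $\mathcal K$.** Let $k\ge1/n$ and $F(u)=\mathcal L\phi(k\cosh u)$. By the strip representation in Appendix A, $\int e^{\pi|\lambda|}|\hat F(\lambda)|^2d\lambda\lesssim n^{2\alpha+1}H_k(\phi)$. Splitting the frequencies at $|\lambda|=2L$ gives $\kappa^2\|F\|_\infty^2\lesssim L\,B_k(\phi)$. Outside $\mathcal K$ we have $u\le\sqrt{2n}\,\ell^{-20}$. Hence
$$\|\kappa A\tilde q\|_{\mathcal K^c}^2\le\ell^{-19}B(\tilde q)\tag{4.17}$$
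for every $\tilde q\in\mathbf H$ with tangential spectrum in $\{|\xi|\ge1/n\}$.

**3. Removal of $EQ$.** Let $q_2$ be the part of $q_1$ with $|\xi|\ge1/n$. By (4.16) and (4.17), $B(q_2)\le\ell^C$. For $|m|\ge2/n$, the low-frequency part of $q_1$ does not interact with itself, so $EQ(q_1)=EQ(q_2,2q_1-q_2)$. Take $T$ from Lemma 4.2 for this pair, and put $q'=q_1-T/\kappa$.

Then $q'-q_1$ is negligible in $\mathbf H$, and (4.14) follows from (4.16). Combining (4.14), (4.15) and (4.17) gives $B^\flat(q')\lesssim\ell^{14}$ and
$$H(U)+\|E\Gamma(\theta)\|^2\ge B^\flat(q')-C\ell^{-5}.$$
Finally, by (4.16), $\|P\Gamma(\theta)+r\|^2\ge\|PQ(q')-r\|_{\mathcal K}^2$ up to a negligible error. On the support of $r$, the complement of $\mathcal K$ lies in $\{s\le2\ell^{-40}\}$. Because of the factor $s^b$, it contributes at most $\ell^{-20}$ to $\|r\|^2$ and to $W_{\mathbf M}(q')$. Expanding the square proves (4.13). ∎

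Now let $\theta$ be admissible with $\mathcal F(\theta)\le\ell^{-2}$, and let $\psi$ be the rescaled envelope of $q'$. We first bound $\mathcal N(q')$.

Choose a smooth compactly supported $w_1$, with bounds as in Proposition 3.3, such that $w+w_1\ge1+a^2$. Let $\mathbf M'$ have entries $(M_1',M_2')=(\ell^{-2}w_1(y),0)$. Then $\|r_{\mathbf M'}\|\prec\ell^{-1}$, and
$$\|PQ(q')\|_{\mathcal K}^2\ge2\langle r_{\mathbf M'},Q(q')\rangle_{\mathcal K}-\|r_{\mathbf M'}\|^2\ge W_{\mathbf M'}(q')-n^C\ell^{-2}.$$
Insert this into (4.13), and apply Lemma 4.5 i) with $w+w_1$ in place of $w$. For this potential, $\mathcal E_2\ge\frac12\|\cdot\|_{H^1}^2$. We obtain $\mathcal F(\theta)\ge\frac13\mathcal N(q')^2-n^C\ell^{-2}$, so $\mathcal N(q')\prec\ell^{-1}$.

We can now use both i) and ii) of Lemma 4.5 in (4.13). This gives
$$\mathcal F(\theta)\ge\Theta\ell^{-2}\big(\mathcal E(\psi)-n^C\ell^{-c}\big).\tag{4.18}$$

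### 4.5. Upper bound for the Tikhonov functional

Let $q_c$ be the state from Lemma 4.5 iii). Convolve it in $z$ with a smooth probability density supported in $(0,1/Z)$, and multiply by $\chi(z/Z)$. Call the result $q^*$.

The convolution multiplies Laplace transforms by a factor of modulus at most one, so it does not increase $B$. The cutoff changes $H$ by $\prec1/Z$, and changes $\kappa A$ negligibly, because all frequencies satisfy $|\xi|\ge1$. By Lemma 4.3 iii), $|q^*-q_c|_1\prec Z^{-1/2}$. Hence $q^*$ also satisfies the inequality of Lemma 4.5 iii).

By Lemma 4.3 ii) and the convolution, $\hat q^*$ is smooth and compactly supported in $(\xi,z)$. Each of its derivatives is bounded by a power of $\ell$. Lemma 4.2 therefore gives $T$ with $\|AT-EQ(q^*)\|\le\ell^{-20}$ and $\|(1+|X|)T\|\le\ell^C$. Define $\theta^*$ by
$$U=\varpi^{-\alpha-1/2}q^*+T/\kappa .$$
Since $h$ is a negative power of $N$, the quantity $\rho^{-2}\|\theta^*\|_{\mathcal H}^2$ differs negligibly from $H(q^*)$. The lower-order terms of the $\mathcal H$-norm do not matter here, because the main part of $\theta^*$ is supported within distance $ChZ$ of $\partial\mathcal O$.

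The potential associated with $\theta^*$ is $q^*+\varpi^{\alpha+1/2}T/\kappa$. As $|1-\varpi^{\alpha+1/2}|\lesssim(h|X|)^{1/4}$, formulas (4.2)–(4.4) give
$$\Gamma(\theta^*)=\kappa Aq^*-PQ(q^*)+O(\ell^{-20}).$$
So $\theta^*$ is admissible, and
$$\mathcal F(\theta^*)=B(q^*)-W_{\mathbf M}(q^*)+\|PQ(q^*)\|^2+O(\ell^{-12})\le\Theta\ell^{-2}\big(\mathcal E(\psi^*)+n^C\ell^{-c}\big).\tag{4.19}$$

### 4.6. Proof of Proposition 4.1

Suppose $J(\theta)\le\inf J+\rho^2\ell^{-3}$. By (4.8), $\mathcal F(\theta)\le\min(0,\mathcal F(\theta^*))+2\ell^{-3}$. By (4.18) and (4.19),
$$\mathcal E(\psi)\le\mathcal E(\psi^*)+n^C\ell^{-c}\le\mathcal E(\psi^*)+n^{-30}$$
for $C_1$ large. So $(\psi_i)$ is an approximate colouring, by Proposition 3.3. It remains to read off $\psi_i$, both from $\theta$ and from $\Gamma(\theta)$.

By $W_0(k_*)[\phi_*]=1$ and Lemma 4.3 iii), there is $z_0\in[L^{-C},L^C]$ with $|\phi_*(z_0)|\ge L^{-C}$. This is the fourth entry of $\mathbf c$. Let $\chi_0$ be a bump of integral one and width $1/n$ at $z_0$. Since $\phi_*$ is Lipschitz, $|\int\phi_*\chi_0|\ge L^{-C}$. Put
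$$\mathfrak l_i(\theta)=\frac{\sqrt{2g}}{\ell\sqrt{d_1d_2}\,\int\phi_*\chi_0}\int q(x,z)\,e^{i\xi_*\cdot x}\chi_i(y)\chi_0(z)\,dX .$$
This functional has norm $\prec1$ for $\|\cdot\|_{\mathcal X}$. Replacing $q$ first by $q'$, and then by the state $q^0$ from the proof of Lemma 4.5, gives $\mathfrak l_i(\theta)-\psi_i\prec\ell^{-1/2}$. Using approximate constants has a negligible effect.

As a functional of $\theta$, $\mathfrak l_i$ is integration against $\kappa$ times the push-forward of $\Omega^{-1}$ times the test function above. The $H^{1/2}$ norm is invariant under the scaling $f\mapsto h^{-1}f(\cdot/h)$. Hence $|\mathfrak l_i(\theta)|\le\kappa\ell^C|\theta|_*$.

Next, define a complex function $q_i$ by $\hat q_i(\xi_*+p)=\widehat{\chi_i(y)}(p)\,\phi_{|\xi_*+p|}$ for $|p|\le\ell^{-1/2}$, and $\hat q_i=0$ elsewhere. Put
$$e_i=\frac{\sqrt{2g}}{\gamma\,\ell\sqrt{d_1d_2}}\ \mathbf 1_{\mathcal K}\,\kappa Aq_i .$$
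By Lemma 4.3 iv), $\|e_i\|\prec1$. By (4.14) and (4.17), in $\langle\Gamma(\theta),e_i\rangle$ we may replace $\Gamma(\theta)$ by $\kappa Aq'$ and drop $\mathbf 1_{\mathcal K}$. By (4.10), the part $q'_\perp$ contributes $\prec\ell^{-1/2}$. On the support of $\hat q_i$ we have $(B_k-H_k)(\phi_k)-\gamma\prec\ell^{-1/2}$. Hence $\langle\Gamma(\theta),e_i\rangle-\psi_i\prec\ell^{-1/2}$, which proves (4.1). ∎

## Appendix A. Proof of Lemma 4.3

Let $\bar W_k$ and $\bar\nu(k)$ denote $W_0(k)$ and $\nu(k)$ with $c_*$ replaced by $c_\alpha L^\beta$. The constant $c_\alpha$ is fixed in Step 2. At the end we set $c_*=c_\alpha L^\beta/\max\bar\nu$. By (W) and (4.3), $\bar\nu(k)\lesssim L^\beta\min(k,k^{-2\alpha})$. So we may assume $L^{-C}\le k\le L^C$.

**Step 1. Passage to a strip.** Put $F(u)=(2\pi)^{-1/2}k^{\alpha+1/2}\mathcal L\phi(k\cosh u)$. This is an even function in the Hardy space of the strip $|\operatorname{Im}u|<\pi/2$. As $\phi$ varies, $F$ ranges over a space that does not depend on $k$. By Plancherel's theorem,
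$$B_k=\int_{\mathbb R}\cosh^{2\alpha+1}(x)\,|F(x+i\pi/2)|^2dx+e^{\pi L}k^{-2\alpha-1}\int_0^\infty|F(u)|^2du .$$

Split $G_k$ into $e^{-k|z-z'|}/2k$ and $-e^{-k(z+z')}/2k$. In (4.6), the second term produces $|\mathcal L\phi(|\zeta|+|\zeta-\xi|)|^2/(2|\zeta-\xi|)$. In elliptic coordinates with foci $0$ and $\xi$, its contribution is seen to be at most $L^C\kappa^{-2}B_k$. The same holds for its derivatives in $\log k$, and we omit it below.

For the first term, use Plancherel's theorem in $z$. With $s=t+i\omega$,
$$\int_0^{2\pi}\frac{\cos2\vartheta\,d\vartheta}{|te^{i\vartheta}-k|^2+\omega^2}=\frac{2\pi}{|s^2-k^2|}\Big(\frac{|s+k|-|s-k|}{|s+k|+|s-k|}\Big)^2.\tag{A.1}$$
Substitute $s=k\cosh u$ with $u=x+i(\pi/2-\sigma)$. Then $|s\pm k|=k(\cosh x\pm\sin\sigma)$, and the Jacobian is $|s^2-k^2|$. With $\mathsf g(t)=t^\beta e^{-2t}$, we find
$$\bar W_k=cL^\beta\int_0^{\pi/2}\!\!\int_{\mathbb R}\mathsf g(k\cosh x\sin\sigma)\,\sin^{2\alpha+3}\sigma\,\cosh^{2\alpha-1}x\ |F(u)|^2\,dx\,d\sigma.\tag{A.2}$$

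**Step 2. The symbol.** Let $R$ be a large power of $L$, and put
$$\mathsf m(u)=\Big(\frac{1+\cosh u}{1+R^{-1}\cosh u}\Big)^{\alpha+1/2},\qquad f(x)=(\mathsf mF)(x+i\pi/2)=(2\pi)^{-1/2}\int\hat f(\lambda)e^{-i\lambda x}d\lambda .$$
We have $|\mathsf m|\le L^C$ on the strip, and $|\mathsf m|^2\le\cosh^{2\alpha+1}x$ on its boundary. At depth $\sigma$ below the boundary, $\mathsf mF$ has Fourier transform $e^{-\sigma\lambda}\hat f$. Hence
$$\|f\|^2\le H_k,\qquad\int e^{-\pi\lambda}|\hat f|^2d\lambda\le L^Ce^{-\pi L}B_k .$$
Let $f_+$ be the part of $f$ with $\lambda\ge L_-:=L-L^{0.1}$. The rest of $f$ has squared norm at most $L^Ce^{-\pi L^{0.1}}B_k$, at every depth $\sigma\in[0,\pi/2]$.

Since $|1+\cosh u|=\cosh x+\sin\sigma$, the weight in (A.2) divided by $|\mathsf m|^2$ equals
$$\sigma^{2\alpha+3}\,\mathsf g(k\sigma\cosh x)\operatorname{sech}^2x+O\big(\sigma^{2\alpha+4}+(kR)^{-1}\big).$$
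The error term contributes $O(L^{-1})B_k$ to $\bar W_k$, because $\|e^{-\sigma\lambda}\hat f_+\|\le e^{-\sigma L_-}\|f\|$. For the same reason we may extend the $\sigma$-integral to $(0,\infty)$.

Now, for any weight $\mathsf w$, the form $\iint\mathsf w(x,\sigma)|f_+(x-i\sigma)|^2dx\,d\sigma$ is that of the Weyl operator with symbol $\int\mathsf w(x,\sigma)e^{-2\sigma\lambda}d\sigma$. Write $\mu=\lambda/L$ and $\varrho=k/L$. For a suitable $c_\alpha$, we obtain
$$\bar W_k=\langle\operatorname{Op}(\mathsf a)f_+,f_+\rangle+O(L^{-1})B_k,\qquad\mathsf a(x,\mu)=\operatorname{sech}^2x\,\Big(\frac{4\varrho\cosh x}{(\mu+\varrho\cosh x)^2}\Big)^\beta.\tag{A.3}$$
Only the values of $\mathsf a$ for $\mu\ge L_-/L$ matter. On $\mu\ge1/2$, all its derivatives are bounded uniformly in $\varrho$.

We use the sharp Gårding inequality [Z, Theorem 4.32]: a non-negative symbol with bounded derivatives has Weyl quantisation at least $-C/L$. The supremum of $\mathsf a$ over $\mu\ge1$ is at most $1$, and it is bounded away from $1$ when $\varrho$ is. So for each $\eta>0$ there is $c(\eta)>0$ with
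$$\bar\nu(k)\le1-c(\eta)\quad\text{for }|\log\varrho|\ge\eta .\tag{A.4}$$

**Step 3. The spectral gap.** Let $\mathsf s(\varrho)=\mathsf a(0,1)=\operatorname{sech}^{2\beta}(\frac12\log\varrho)$ and $Z_k=\mathsf s(\varrho)B_k-\bar W_k$. Let $\mathsf e_1<\mathsf e_2$ be the two lowest Dirichlet eigenvalues of $-d^2/dy^2+\beta y$ on $(0,\infty)$. Fix $\varepsilon>0$ with $(1+3\varepsilon)\mathsf e_1<(1-3\varepsilon)\mathsf e_2$.

The symbol $\mathsf a$ is even in $x$ and decreasing in $\mu$. For $\varrho=1$ it equals $1-x^2-\beta(\mu-1)$ to leading order. So for small $\eta$, $|\log\varrho|\le\eta$ and $\mu\ge1-\eta$,
$$\mathsf a(0,\mu)-C\tilde x^2\le\mathsf a(x,\mu)\le\mathsf a(0,\tilde\mu)-(1-\varepsilon)\tilde x^2 .$$
Here $\tilde x$ and $\tilde\mu-1$ are smooth truncations of $|x|$ and $\mu-1$, between the levels $\eta$ and $2\eta$. Put
$$\mathcal D_k=\big(B_k-\|f_+\|^2\big)+\int\min(x^2,\eta^2)|f_+|^2dx+\beta\int\min\Big(\frac{\lambda-L_-}L,\eta\Big)|\hat f_+|^2d\lambda .$$
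All three terms are non-negative. By (A.3) and Gårding's inequality,
$$(1-2\varepsilon)\mathcal D_k-CL^{-0.9}B_k\le Z_k\le C\mathcal D_k+CL^{-0.9}B_k.\tag{A.5}$$

Rescale by $\lambda=L_-+L^{1/3}y$. Consider a sequence with $L\to\infty$, $B_k=1$ and $\mathcal D_k=O(L^{-2/3})$. The rescaled functions $\hat f_+$ are tight in both position and frequency, so they are precompact in $L^2$. By Fatou's lemma, every limit lies in $H^1(\mathbb R)$, vanishes for $y<0$, and has Airy energy at most $\liminf L^{2/3}\mathcal D_k$. So the second min–max level of $Z_k/B_k$ is at least $(1-3\varepsilon)\mathsf e_2L^{-2/3}$ for large $L$.

For the first level, take $\varphi\in C_c^\infty(0,\infty)$ with Airy quotient close to $\mathsf e_1$. Let $F_1$ be the even function on the strip whose boundary values have Fourier transform $\varphi((\lambda-L-L^{0.1})/L^{1/3})$ for $\lambda>0$. Take $F=F_1/(1+\cosh u)^{\alpha+1/2}$. Then $f_+$ agrees with the boundary values of $F_1$, and $B_k$ agrees with $\|f_+\|^2$, both up to relative errors $O(1/L)$. Near $\mu=1$ we have $\mathsf a\ge\mathsf a(0,\mu)-(1+\varepsilon)\tilde x^2-C\tilde x^4$. Gårding's inequality gives $Z_k/B_k\le(1+3\varepsilon)\mathsf e_1L^{-2/3}$ for this $F$.

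Thus, for $|\log\varrho|\le\eta$, the eigenvalue $\bar\nu$ is simple with gap at least $cL^{-2/3}$, and
$$\bar\nu=\mathsf s(\varrho)-\mathsf z,\qquad\mathsf z=O(L^{-2/3}).\tag{A.6}$$

**Step 4. Concavity.** Let primes denote derivatives in $\log k$ at fixed $F$. Since $|(t\partial_t)^j\mathsf g(t)|\le C_j\mathsf g(t/2)$, formula (A.2) shows that every derivative of $\bar W$, $B$ and $Z$ is bounded by $C_jB$. Perturbation theory gives ii).

Fix $k_0$ with $|\log(k_0/L)|\le\eta$, and let $F_0$ be the normalised eigenfunction there. Put
$$\tilde Z_k=Z_k-\mathsf z(k_0)B_k,\qquad Z^+=\tilde Z_{k_0}+L^{-2/3}B_{k_0}.$$
The forms $\mathcal D_k$ are uniformly comparable on this interval. So (A.5) gives $|\tilde Z_k|\lesssim Z^+$ throughout it. All higher derivatives are bounded by $C_jL^{2/3}Z^+$. Interpolating between order zero and a high order, for each fixed $F$, gives
$$|\tilde Z'|+|\tilde Z''|\lesssim L^{0.1}Z^+ .$$
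We have $Z^+(F_0)=L^{-2/3}$, so $\mathsf z'=\tilde Z'(F_0)=O(L^{0.1-2/3})$. On the orthogonal complement of $F_0$, the gap gives $Z^+\lesssim\tilde Z_{k_0}$. The second-order perturbation formula yields
$$\mathsf z''=(\tilde Z''-2\mathsf z'B')(F_0)-2\sup_{F\perp F_0}\frac{|(\tilde Z'-\mathsf z'B')(F,F_0)|^2}{\tilde Z_{k_0}(F)}=O(L^{0.2-2/3}).$$
Since $\mathsf s''=-\beta/2$ at $\varrho=1$, the function $\bar\nu$ is uniformly strictly concave in $\log k$ on $|\log\varrho|\le\eta$. Together with (A.4) and (A.6), this proves i).

**Step 5. Parts iii) and iv).** On $z>2$, the eigenvalue equation expresses $(k^2-\partial_z^2)^\alpha\phi_k$ as a sum of two terms. The term coming from $W_0$ has norm at most $L^C$ in $L^2((1+z)^6dz)$, by (4.3) and (4.6). The term coming from $\kappa^2A^*A$ is at most $C\kappa e^{-kz}\le Ce^{-z}$, since $k\ge0.9L$. Cut $\phi_k$ off near $z=2$, and apply the exponentially decaying fundamental solution of $(k^2-\partial_z^2)^\alpha$. This gives iii).

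For iv), keep $W_0$ fixed and replace $L$ by $L+\sqrt L$ in the definition of $B_k$. By (A.4) and (A.6), this multiplies $\max\nu$ by
$$(1+L^{-1/2})^{-\beta}\big(1+O(L^{-2/3})\big)\le1-cL^{-1/2}.$$
Testing with $\phi_*$ gives $1\le(1-cL^{-1/2})(1+e^{\pi\sqrt L}\gamma)$, and iv) follows. ∎

## Appendix B. Auxiliary results

### B.1. Proof of Lemma 4.2

Let $y=EQ(q,q')$, extended evenly in $u$, and let $\lambda$ be the Fourier variable dual to $u$. We first show that $y$ is essentially band-limited in $\lambda$.

Let $j=\lfloor cL\rfloor$ with $c$ small. By repeated convolution, choose a cutoff $\chi_j$ on $\mathbb R^3$ equal to $1$ on the ball of radius $1/4$ and supported in the ball of radius $1/2$, whose derivatives of order $i\le2j$ are at most $(Cj)^i$. Multiplying $G(X,X')$ by $\chi_j((X-X')/z')$ and by its complement splits $Q$ as $Q_{\rm near}+Q_{\rm far}$.

**The far part.** The operator $\mathcal T=-(z\partial_z)^2-z^2\Delta_x$ is essentially self-adjoint on $C_c^\infty\subset L^2(dX/z)$. It is diagonalised, with eigenvalue $\lambda^2$, by the Kontorovich–Lebedev transform [Y]. For $z\hat q$, this transform is
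$$\int\hat q(\xi,z)K_{i\lambda}(|\xi|z)\,dz=\int_0^\infty\cos(\lambda u)\,\mathcal L\hat q(\xi,\cdot)(|\xi|\cosh u)\,du,$$
and its Plancherel measure is $2\pi^{-2}\lambda\sinh(\pi\lambda)\,d\lambda$. Splitting at $\lambda=L/2$, we obtain $zq=zq_0+\mathcal T^j(zq_j)$, with
$$|q_0|_1^2\lesssim Le^{\pi L/2}\|Aq\|^2\le L\kappa^{-1}B(q),\qquad|q_j|_1\le(L/2)^{-2j}|q|_1 .$$
On the support of $1-\chi_j$, the function $G(\cdot,X')$ is positive and harmonic in the ball of radius $z/5$ about $X$. Cauchy's estimates and Leibniz' rule therefore give
$$\big|\mathcal T^j\big((1-\chi_j)\,G(\cdot,X')\,\mathsf e_\eta\big)\big|\le(Cj)^{2j}\,G(X,X')\,e^{-|\eta|z/2}.$$
Since $G\ge0$, the proof of (4.3) applies. It shows that
$$\|Q_{\rm far}\|\lesssim\big(|q_0|_1+(Cj/L)^{2j}|q|_1\big)\,|q'|_1,$$
which is negligible.

**The near part.** The quantities $\eta$, $|\eta|$ and $s$ are entire functions of $u$, and
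$$\mathsf e_\eta(X)\mathsf e_{\eta'}(X')=e^{im\cdot x'-sz'}\,e^{i\eta\cdot(x-x')-|\eta|(z-z')}.$$
Suppose $|X-X'|\le z'/2$ and $|\operatorname{Im}u|\le c$. Then the modulus of this product is at most $\exp(-|m|\cosh(\operatorname{Re}u)(z+z')/8)$. So $Q_{\rm near}$ obeys (4.3) on these shifted lines. By Plancherel's theorem,
$$\|e^{c|\lambda|}\,\widehat{EQ_{\rm near}}\|\lesssim|q|_1|q'|_1 .$$
Therefore, for $\Lambda=C\log\ell$, the part $y_\Lambda$ of $y$ with $|\lambda|\le\Lambda$ satisfies $\|y-y_\Lambda\|\le\ell^{-21}$.

**Construction of $T$.** The function $y_\Lambda$ is even and entire in $u$, so it is entire in $s=|m|\cosh u$. On $\operatorname{Re}s\ge0$ it is bounded by $C\Lambda^{1/2}e^{\pi\Lambda/2}\|y(m,\cdot)\|$. Let $S$ be a large power of $\ell$, and let $\chi_S(m)$ be a smooth cutoff to $1/S\le|m|\le S$. Define $T$ by
$$2\pi\,\mathcal L\hat T(m,\cdot)(s)=\chi_S(m)\,(1+s/S)^{-\alpha-1}\,y_\Lambda .$$
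By the Paley–Wiener theorem, $T\in\mathbf H$ and $H(T)\le\ell^{C'}$. From (4.3) and the hypotheses,
$$\|sy\|\le\ell^C,\qquad\|y\mathbf 1_{|m|\le2/S}\|\le\ell^CS^{-1/2}.$$
Hence $\|AT-y\|\le\ell^{-20}$ for $S$ large enough.

To bound $\||X|T\|$, differentiate the defining formula in $s$ and $m$ on $\operatorname{Re}s=0$. There, the derivatives of $u$ are at most $S$, and $\partial_u$ costs a factor $\Lambda$. At fixed $(u,v)$ we have $|\partial\eta/\partial m|\lesssim s/|m|\le Ss$. Finally, $\nabla_\eta$ and $\nabla_{\eta'}$ insert a factor bounded by $C|X|$ into (4.3). All these terms are at most $\ell^{C'}$. ∎

### B.2. Proof of Lemma 4.4

Write $y\equiv y'$ if $y-y'=AT$ for an explicit $T\in C_c^\infty(\mathbb R^3_+)$ whose support and derivatives are polynomially bounded in $\ell$. Since $2\nabla\mathsf e_\eta\cdot\nabla\mathsf e_{\eta'}=\Delta(\mathsf e_\eta\mathsf e_{\eta'})$, we have $\int f\,\nabla\mathsf e_\eta\cdot\nabla\mathsf e_{\eta'}\equiv0$ for functions $f$ of this kind.

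Let $\varphi(z)$ be the $b$-th derivative of a bump of integral one and width $\ell^{-20}$ at $z=1$. In the definition of $r$, remove the cutoff and replace $s^be^{-s}$ by $\mathcal L\varphi(s)$. Call the result $\tilde r$. Then
$$\|r-\tilde r\|\prec\|\nabla^{b+2}\mathbf M\|+\ell^{-20}\|\mathbf M\|\prec\ell^{-14}.$$
Regard $\tilde{\mathbf M}=(2\pi)^{-1}c_*\mathbf M(x)\varphi(z)$ as a $3\times3$ matrix field. Then
$$\tilde r\equiv\int\tilde{\mathbf M}\,\nabla\mathsf e_\eta\cdot\nabla\mathsf e_{\eta'} .$$

Let $\mathbf n_1,\dots,\mathbf n_5$ be the three coordinate directions and the two horizontal diagonal directions. The identity matrix is a combination of the $\mathbf n_j\otimes\mathbf n_j$ with strictly positive coefficients, and $\tilde{\mathbf M}$ lies in their span. Choose a cutoff $\tilde\chi$, supported in $z\ge1/2$ and equal to one on the support of $\tilde{\mathbf M}$. Taking square roots of positive coefficients, we find smooth $a_j$ with
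$$2\sum_ja_j^2\,\mathbf n_j\otimes\mathbf n_j=\tilde{\mathbf M}+\ell^C\tilde\chi^2I .$$
Their derivatives of order $i$ are at most $C_i\ell^{C(i+1)}$. For $K$ a large power of $\ell$, put
$$q_{\rm osc}=K^2\sum_ja_j\cos(K\mathbf n_j\cdot X).$$

On $z\ge1/2$, each derivative of $\mathsf e_\eta$ is $O(e^{-|\eta|/4})$. Repeated integration by parts shows that $\|Aq_{\rm osc}\|$ decays faster than any power of $\ell$. So $\kappa Aq_{\rm osc}$ is negligible.

To compute $Q(q_{\rm osc})$, conjugate $-\Delta$ by $e^{iK\mathbf n\cdot X}$ and expand:
$$(K^2-2iK\partial_{\mathbf n}-\Delta)^{-1}=K^{-2}+2iK^{-3}\partial_{\mathbf n}+K^{-4}(\Delta-4\partial_{\mathbf n}^2)+\cdots .$$
We truncate this series at a high order and bound the remainder by (4.3). Terms with a non-zero total phase decay faster than any power of $\ell$. The terms of order $K^{-3}$ cancel between $\mathbf n$ and $-\mathbf n$. Hence, with error at most $\ell^C/K$ in norm,
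$$Q(q_{\rm osc})=\frac12\sum_j\int a_j\mathsf e_\eta\,(K^2+\Delta-4\partial_{\mathbf n_j}^2)(a_j\mathsf e_{\eta'})\equiv2\sum_j\int a_j^2\,\partial_{\mathbf n_j}\mathsf e_\eta\,\partial_{\mathbf n_j}\mathsf e_{\eta'}\equiv\tilde r .$$
The middle step is an integration by parts. Thus $Q(q_{\rm osc})=\tilde r+AT_0+O(\ell^{-14})$ for an explicit $T_0$.

Let $\theta_0$ correspond to the potential $q=q_{\rm osc}+T_0/\kappa$. Then $\theta_0\in C_c^\infty(\mathcal O)$ and $\|\theta_0\|_{\mathcal H}\le\rho\ell^C$. By (4.2), $\Gamma(\theta_0)=-\tilde r+O(\ell^{-14})$. ∎
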